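# Induced regular subgraphs: a solution to Szemerédi's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1975 Szemerédi asked how many edges force an $n$-vertex graph to contain an *induced* $k$-regular subgraph. We show that the answer is $\Theta_k(n\log\log n)$ for every $k\ge3$. The proof uses McCarty's idea of passing to an induced bipartite subgraph in which one side is exactly regular and much larger than the other. The method also sharpens the known bounds for the non-induced problem of Erdős and Sauer: the coefficient of $n\log\log n$ there is $k^2/2+O(k)$.

## 1. Introduction

Graphs are finite and simple, regular subgraphs are non-empty, and logarithms are natural. A graph is $K_{s,s}$-free if it has no $K_{s,s}$ subgraph, induced or not.

Let $f(n,k)$ be the maximum number of edges in an $n$-vertex graph with no $k$-regular subgraph. Let $F(n,k)$ be the maximum when only induced $k$-regular subgraphs are forbidden. Clearly $f(n,k)\le F(n,k)$, and both equal $n-1$ for $k=2$. Erdős's 1975 survey [8] records the problem of Erdős and Sauer of estimating $f(n,k)$, and the problem of Szemerédi of estimating $F(n,k)$.

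### Previous results

Pyber, Rödl and Szemerédi [17] proved that $f(n,k)=\Omega(n\log\log n)$ for $k\ge3$. Janzer and Sudakov [10] proved the matching bound $f(n,k)=O_k(n\log\log n)$. Chakraborti, Janzer, Methuku and Montgomery [5] then showed that
$$ck^2n\log\log n\le f(n,k)\le Ck^2n\log\log n\qquad(n\ge n_0(k))$$
for absolute constants $c,C>0$.

Much less was known about $F(n,k)$. Erdős [8] proved $F(n,3)=O(n^{5/3})$ by finding a $K_4$ or an induced $K_{3,3}$. The later upper bounds that we know of also come from induced Turán theorems for a fixed regular graph.

- The theorem of Loh, Tait, Timmons and Zhou [15] gives $F(n,k)=O_k(n^{2-1/k})$.
- The theorem of Hunter, Milojević, Sudakov and Tomon [9] on induced cubes gives $F(n,3)=O(n^{8/5})$.
- The theorem of Dong, Gao, Li and Liu [7] on induced prisms gives $F(n,3)=O(n^{3/2})$.

All of these exceed the lower bound by a power of $n$.

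### New results

Our main theorem determines the order of $F(n,k)$ for every $k\ge3$.

**Theorem 1.** *For every $k\ge3$ there is $C_k$ such that, for all $\Delta\ge3$, every graph with maximum degree at most $\Delta$ and average degree at least $C_k\log\log\Delta$ contains $K_{k+1}$ or an induced bipartite $k$-regular subgraph. Consequently,*
$$F(n,k)=\Theta_k(n\log\log n).$$

In particular, every regular graph of sufficiently large degree has an induced $k$-regular subgraph. We deduce Theorem 1 from the following statement, which makes no assumption on the maximum degree.

**Theorem 2.** *For all $k,s,g\ge3$ there is $D_0$ such that every $K_{s,s}$-free graph containing a $D$-regular subgraph with $D\ge D_0$ contains an induced bipartite $k$-regular subgraph of girth greater than $g$.*

Our last result concerns the leading constant. For $k\ge3$ and $x>0$ put
$$\varphi(x)=\sum_{i=0}^{k-1}e^{-i/x}.$$
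This function increases strictly from $1$ to $k$. Define $\alpha_k<\beta_k$ by
$$\varphi(\alpha_k)=k-\frac{k}{k-1},\qquad \varphi(\beta_k)=k-1.$$
Let $F_\triangle(n,k)$ be the maximum number of edges in a triangle-free $n$-vertex graph with no induced $k$-regular subgraph.

**Theorem 3.** *For fixed $k\ge3$ and $n\to\infty$, both $f(n,k)$ and $F_\triangle(n,k)$ lie between*
$$(\alpha_k-o(1))\,n\log\log n\qquad\text{and}\qquad(\beta_k+o(1))\,n\log\log n.$$

The inequalities $u/(1+u)\le1-e^{-u}\le u$ for $u\ge0$ give $\binom k2/(x+k-1)\le k-\varphi(x)\le\binom k2/x$. Hence
$$\frac{(k-1)(k-3)}2\le\alpha_k<\beta_k\le\frac{k(k-1)}2.$$
Thus Theorem 3 reduces the constant-factor gap of [5] to a factor $1+O(1/k)$. For $k=3$ we have $\alpha_3=1/\log(1+\sqrt3)>0.99$ and $\beta_3=1/\log\frac{1+\sqrt5}{2}<2.08$.

### Method and credit

The main lemma of McCarty [16, Lemma 7] uses random vertex sampling to find an induced bipartite subgraph $(A,B)$ in which all vertices of $A$ have the same prescribed degree and $|A|$ is much larger than $|B|$. The vertices of $A$ are then the edges of a uniform hypergraph on $B$, and every subhypergraph corresponds to an *induced* subgraph. McCarty uses this to eliminate $4$-cycles.

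We take the prescribed degree to be $k$, so that a $k$-regular subhypergraph is an induced $k$-regular subgraph. For this we need versions of her lemma that apply to non-bipartite graphs and also control the degrees in $B$. The random choice of an independent set $B$ is in the spirit of Kwan, Letzter, Sudakov and Tran [14]. Lemma 8 adapts McCarty's proof of [16, Theorem 2].

We find the regular subhypergraph as a sunflower of matchings with a common vertex set. This device is due to Kim [12], building on Dellamonica et al. [6], and was developed by Janzer, Sudakov and Tomon [11]. Sunflowers are also used in [5]. To get bounds independent of the number of vertices, we combine the device with a recent theorem of Bucić, He and Lee [4].

## 2. Tools

A *$k$-sunflower* is a collection of $k$ distinct sets whose pairwise intersections all equal one set, the *kernel*. We quote four results.

**(T1)** (Janzer–Sudakov [10].) For every $D$ there is $C$ such that, for $\Delta\ge3$, every graph with maximum degree at most $\Delta$ and average degree at least $C\log\log\Delta$ has a $D$-regular subgraph.

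**(T2)** (Kővári–Sós–Turán [13].) A $K_{s,s}$-free graph on $n$ vertices has $O_s(n^{2-1/s})$ edges.

**(T3)** (Bell–Chueluecha–Warnke [3], refining [2, 18].) There is an absolute constant $C$ such that every family of $t$-element sets with no $k$-sunflower has at most $(Ck\log(2t))^t$ members.

**(T4)** (Tao [19].) Let $X$ be finite. Call a function $X^k\to\mathbb Q$ a *slice* if it is a function of one variable times a function of the other $k-1$ variables. The indicator function of $x_1=\dots=x_k$ is not a sum of fewer than $|X|$ slices.

The next lemma, with a better constant, is the vector sunflower theorem of Bucić, He and Lee [4]. For completeness we give a short variant of their proof.

**Lemma 4.** *Let $k\ge3$ and $X\subseteq[q]^t$. Suppose $X$ does not contain $k$ distinct vectors whose entries in each coordinate are all equal or pairwise distinct. Then*
$$|X|\le\left(\tbinom k2\,q^{1-1/(k-1)}\right)^t.$$

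*Proof.* Choose $P\in\mathbb Q[z_1,\dots,z_k]$ that agrees on $[q]^k$ with the indicator of $z_1=\dots=z_k$. Divide $P$ by $V=\prod_{i<j}(z_i-z_j)$ in the lexicographic monomial order. This gives $P=QV+T$, where no monomial of $T$ is divisible by the leading monomial $\prod_i z_i^{k-i}$ of $V$. Therefore
$$T=\sum_{i=1}^{k-1}\ \sum_{u=0}^{k-i-1}z_i^u\,T_{i,u},\tag{1}$$
where $T_{i,u}$ does not involve $z_i$. Also $T=P$ wherever two variables are equal.

For $x^1,\dots,x^k\in X$ put
$$\Phi(x^1,\dots,x^k)=\prod_{c=1}^tT(x^1_c,\dots,x^k_c).$$
If $\Phi\ne0$, then in each coordinate the entries are all equal or pairwise distinct. By hypothesis two of the vectors coincide, and so all of them do. Conversely $\Phi(x,\dots,x)=1$. Thus $\Phi$ is the indicator of the diagonal of $X^k$.

Use (1) to expand $\Phi$ into $\binom k2^t$ terms. In each term, some index $i$ is chosen on a set $I$ of at least $t/(k-1)$ coordinates. The term is a monomial in $(x^i_c)_{c\in I}$ times a function not involving these variables. Splitting according to the value of $(x^i_c)_{c\notin I}$ writes it as a sum of $q^{t-|I|}$ slices. Now apply (T4). ∎

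## 3. Frames

**Definition 5.** A *$k$-frame* in a graph $G$ consists of pairwise disjoint non-empty vertex sets $A,B_1,\dots,B_k$ such that

- $A$ and $B=B_1\cup\dots\cup B_k$ are independent sets of $G$, and
- every vertex of $A$ has exactly one neighbour in each $B_i$.

**Proposition 6.** *For every $k\ge3$ there is $C$ with the following property. Let $A,B_1,\dots,B_k$ be a $k$-frame in $G$ with $|A|=m$, in which every vertex of $B$ has at most $M$ neighbours in $A$. If $G[A\cup B]$ has no induced $k$-regular subgraph, then*
$$\prod_{i=1}^k\frac m{|B_i|}\le C\,M^{k-1}\min\left\{M^{1-1/(k-1)},\ \log(2m)\right\}.$$

*Proof.* We work in $G[A\cup B]$. Call $P\subseteq A$ a *packing* if its vertices have pairwise disjoint neighbourhoods. Put $t=\lceil m/(2kM)\rceil$.

Each vertex of $A$ shares a neighbour with at most $kM$ vertices of $A$, itself included. So a packing of size $j\le t-1$ can be extended in at least $m-jkM\ge m/2$ ways. The number of packings of size $t$ is therefore at least $(m/2)^t/t!\ge(m/(2t))^t$.

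The neighbourhood of such a packing has exactly $t$ vertices in each $B_i$, so there are at most $\prod_i(e|B_i|/t)^t$ possible neighbourhoods. Hence there is a family $\mathcal P$ of packings of size $t$, all with the same neighbourhood $S$, such that
$$|\mathcal P|^{1/t}\ge\frac{m\,t^{k-1}}{2e^k\prod_i|B_i|}\ge\frac1{(2ek)^kM^{k-1}}\prod_{i=1}^k\frac m{|B_i|}.\tag{2}$$

Suppose $P_1,\dots,P_k\in\mathcal P$ form a sunflower with kernel $K$. The sets $P_j\setminus K$ are non-empty and pairwise disjoint. For each $j$, the neighbourhoods of the vertices in $P_j\setminus K$ partition $B'=S\setminus N(K)$. Put $A'=\bigcup_j(P_j\setminus K)$. Every vertex of $B'$ has exactly $k$ neighbours in $A'$, and every vertex of $A'$ has all its $k$ neighbours in $B'$. So $G[A'\cup B']$ is $k$-regular, a contradiction.

Thus $\mathcal P$ has no $k$-sunflower. Since $t\le m$, (T3) gives $|\mathcal P|^{1/t}=O_k(\log(2m))$.

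For the other bound, write $S\cap B_1=\{v_1,\dots,v_t\}$. For each $c$, number the neighbours of $v_c$ by distinct elements of $[q]$, where $q=\lfloor M\rfloor$. Encode $P\in\mathcal P$ by the vector whose $c$th entry is the number of the unique neighbour of $v_c$ in $P$. This encoding is injective, since every vertex of $P$ is adjacent to exactly one $v_c$.

If $k$ distinct code vectors had all-equal or pairwise distinct entries in each coordinate, then every vertex of $A$ would lie in none, one or all of the corresponding packings. These packings would form a sunflower. So Lemma 4 applies and gives $|\mathcal P|^{1/t}\le\binom k2M^{1-1/(k-1)}$.

Combining the two bounds with (2) proves the proposition. ∎

## 4. Proofs of Theorems 1 and 2

Call a non-empty graph $G$ *$(\Delta,\varepsilon)$-balanced* if its maximum degree is at most $\Delta$ and $e(G)\ge\Delta^{1-\varepsilon}|V(G)|$. Starting from a regular subgraph, we find a balanced induced subgraph, then one of large girth, and then a frame.

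The first step repeatedly removes vertices of high degree, a standard regularisation idea (compare [1]). The regular subgraph guarantees that the process stops while the degrees are still large.

**Lemma 7.** *For all $\varepsilon\in(0,1)$ and $\Delta_0$ there is $D_0$ such that every graph $G$ with a $D$-regular subgraph, $D\ge D_0$, has a $(\Delta,\varepsilon)$-balanced induced subgraph for some $\Delta\ge\Delta_0$.*

*Proof.* Choose a positive integer $j_0$ with $2^{j_0}\ge\Delta_0$ and $\sum_{j>j_0}4\cdot2^{-\varepsilon j}\le1/4$. Put $D_0=2^{j_0+2}$. Let $R$ be a $D$-regular subgraph of $G$, with $n$ vertices.

Choose $J>j_0$ with $2^J\ge n$, and put $U_J=V(R)$. For $j=J,J-1,\dots,j_0+1$, let $X_j$ be the set of vertices of degree greater than $2^{j-1}$ in $G[U_j]$, and put $U_{j-1}=U_j\setminus X_j$. Then $G[U_j]$ has maximum degree at most $2^j$ for all $j_0\le j\le J$.

If $|X_j|\ge4\cdot2^{-\varepsilon j}n$ for some $j$, then
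$$e(G[U_j])\ge2^{j-2}|X_j|\ge2^{(1-\varepsilon)j}n,$$
so $G[U_j]$ is $(2^j,\varepsilon)$-balanced.

Otherwise at most $n/4$ vertices are removed in total. Then $U_{j_0}$ spans at least $Dn/2-Dn/4\ge2^{j_0}n$ edges of $R$. This is impossible, since $G[U_{j_0}]$ has maximum degree at most $2^{j_0}$. ∎

**Lemma 8.** *Fix $s,g\ge3$ and $\eta\in(0,1)$, and put $\varepsilon=\eta/(2sg)$. For sufficiently large $\Delta$, every $K_{s,s}$-free $(\Delta,\varepsilon)$-balanced graph $G$ has a $(5\Delta^{1/(sg)},\eta)$-balanced induced subgraph of girth greater than $g$.*

*Proof.* Put $n=|V(G)|$, $x=\Delta^{1/(sg)}$ and $p=x/\Delta$. Implicit constants depend only on $s$ and $g$.

Let $3\le\ell\le g$. In a cycle $v_1\dots v_\ell$ there are at most $n\Delta^{\ell-3}$ choices for $v_1,\dots,v_{\ell-2}$. The last two vertices form an edge inside $N(v_1)\cup N(v_{\ell-2})$, a set of at most $2\Delta$ vertices. By (T2), $G$ has $O(n\Delta^{\ell-1-1/s})$ cycles of length $\ell$.

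Let $S$ contain each vertex independently with probability $p$, and let $Z$ count the cycles of length at most $g$ in $G[S]$. Since $\Delta^{-1/s}=x^{-g}$,
$$\mathbb EZ=\sum_{\ell=3}^gO(pn\,x^{\ell-1-g})=O(pn/x).$$

Let $S'$ consist of the vertices of $S$ with at most $5x$ neighbours in $S$. Fix an edge $uv$ and condition on $u,v\in S$. The expected number of neighbours of $u$ in $S\setminus\{v\}$ is at most $x$. By Markov's inequality, $u\notin S'$ with conditional probability at most $1/4$, and the same holds for $v$. Hence
$$\mathbb E\,e(G[S'])\ge\tfrac12p^2e(G)\ge\tfrac12pn\,x^{1-\eta/2}.$$

Obtain $G'$ from $G[S']$ by deleting a vertex from each cycle of length at most $g$. This removes at most $5xZ$ edges. For large $\Delta$,
$$\mathbb E\left[e(G')-(5x)^{1-\eta}|S|\right]\ge pn\left(\tfrac12x^{1-\eta/2}-O(1)-(5x)^{1-\eta}\right)>0.$$
Any outcome with $e(G')>(5x)^{1-\eta}|S|$ gives the required subgraph. ∎

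The next lemma is our version of McCarty's lemma. Its new feature is that $|A|/|B|$ is almost as large as the maximum degree on the side $B$.

**Lemma 9.** *Fix $k\ge3$ and put $\eta=1/(4k^4)$. Let $\Delta$ be sufficiently large and put $M=\Delta^{1/k}$. Every $(\Delta,\eta)$-balanced graph $G$ of girth at least $5$ has a $k$-frame in which every vertex of $B$ has at most $M$ neighbours in $A$, and*
$$|A|\ge M^{1-1/(2k^2)}|B|.$$

*Proof.* Put $n=|V(G)|$ and $p=1/(10\Delta M)$. Independently, each vertex receives label $i$ with probability $p$ for each $i\in[k]$, and is unlabelled with probability $1-kp$. Call a vertex *active* if it is unlabelled and has exactly one neighbour of each label.

Let $B_i$ be the set of vertices of label $i$ that have no labelled neighbour and at most $M$ active neighbours. Put $B=\bigcup_iB_i$. Let $A$ be the set of active vertices that have no active neighbour and whose $k$ labelled neighbours all lie in $B$. If $A\neq\emptyset$, these sets form a $k$-frame with the required degree bound.

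Fix a vertex $v$ and distinct neighbours $b_1,\dots,b_k$ of $v$. Let $E$ be the event that each $b_i$ has label $i$ and all other vertices of $N[v]=N(v)\cup\{v\}$ are unlabelled. Then
$$\mathbb P(E)\ge p^k(1-kp\Delta)\ge p^k/2.$$
Condition on $E$. This does not affect the labels outside $N[v]$. We have $v\in A$ unless one of the following occurs.

1. *Some $b_i$ has a labelled neighbour.* As $G$ is triangle-free, all neighbours of $b_i$ other than $v$ lie outside $N[v]$. So this has probability at most $k^2p\Delta=k^2/(10M)$.

2. *Some neighbour $w$ of $v$ is active.* All neighbours of $w$ other than $v$ lie outside $N[v]$, so $w$ is active with probability at most $(p\Delta)^k$. The total probability is at most $\Delta(p\Delta)^k=10^{-k}$.

3. *Some $b_i$ has more than $M$ active neighbours.* Let $w\in N(b_i)\setminus\{v\}$. By the girth assumption, $b_i$ is the only neighbour of $w$ in $N[v]$. So $w$ is active with probability at most $(p\Delta)^{k-1}$. The expected number of such active $w$ is at most $\Delta(p\Delta)^{k-1}=10^{1-k}M$. Since $M-1\ge M/2$, Markov's inequality and a union bound over $i$ give probability at most $2k\cdot10^{1-k}\le0.06$.

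For large $\Delta$ it follows that $\mathbb P(v\in A\mid E)\ge1/2$. For fixed $v$, the events $E$ for different tuples $(b_1,\dots,b_k)$ are disjoint. The average degree of $G$ is at least $2\Delta^{1-\eta}\ge\Delta^{1-\eta}+k$, so convexity gives
$$\mathbb E|A|\ge\frac{p^k}4\sum_v\max\{\deg(v)-k,0\}^k\ge\frac n4\left(p\Delta^{1-\eta}\right)^k=\frac{n\,M^{-1/(4k^2)}}{4\cdot10^k\,\Delta}.$$
On the other hand, $\mathbb E|B|\le kpn=kn/(10\Delta M)$. For large $\Delta$ we obtain
$$\mathbb E\left[|A|-M^{1-1/(2k^2)}|B|\right]>0,$$
and some outcome gives the required frame. ∎

**Proof of Theorem 2.** We may assume $g\ge4$. Put $\eta=1/(4k^4)$ and $\varepsilon=\eta/(2sg)$, and apply Lemmas 7, 8 and 9 in turn. We obtain a $k$-frame inside an induced subgraph of girth greater than $g$. Its parameter $M$ exceeds any prescribed constant if $D_0$ is large enough, and
$$\prod_{i=1}^k\frac{|A|}{|B_i|}\ge M^{k-1/(2k)}.$$
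For large $M$ this is greater than the bound $CM^{k-1/(k-1)}$ of Proposition 6. So $G[A\cup B]$ has an induced $k$-regular subgraph. That subgraph is bipartite and has girth greater than $g$. ∎

**Proof of Theorem 1.** By Ramsey's theorem, choose $s\ge3$ so that every graph on $s$ vertices contains $K_{k+1}$ or an independent set of size $k$. Take $D=D_0(k,s,3)$ from Theorem 2, and let $C_k$ be the constant given by (T1) for this $D$.

Let $G$ satisfy the hypothesis and contain no $K_{k+1}$. If $G$ contains $K_{s,s}$, then each side contains an independent set of size $k$, and together these induce $K_{k,k}$. Otherwise $G$ is $K_{s,s}$-free and has a $D$-regular subgraph by (T1), so Theorem 2 applies.

A copy of $K_{k+1}$ is itself an induced $k$-regular subgraph, so taking $\Delta=n$ gives $F(n,k)=O_k(n\log\log n)$. The lower bound follows from $F(n,k)\ge f(n,k)$ and [17], or from Section 6. ∎

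## 5. The upper bound in Theorem 3

Fix $\beta>\beta_k$ and put $\delta=\varphi(\beta)-(k-1)>0$. Let $n$ be large and write $\omega=\log\log n$. Implicit constants depend only on $k$ and $\beta$.

Let $G$ be an $n$-vertex graph such that either

- (a) $G$ has no $k$-regular subgraph, or
- (b) $G$ is triangle-free and has no induced $k$-regular subgraph.

We show that $e(G)\le(\beta+o(1))n\omega$. As in [10], we group vertices by degree.

**Step 1: reduction to edges between low and high degrees.** In both cases $G$ has no induced $k$-regular subgraph. Applying Theorem 1 to all induced subgraphs shows that $G$ is $d$-degenerate, where $d=\lceil C_k\omega\rceil$. Fix an orientation of $G$ with all out-degrees at most $d$. In particular $e(G)\le dn$.

Let $H$ be the set of vertices of degree at least $e^{\omega^2}$, so $|H|\le2dne^{-\omega^2}$. Define the *level* of $v\in H$ to be $\lfloor\log\deg_G(v)\rfloor$. Levels are integers in $[\omega^2-1,\log n]$, and
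$$\text{at most }2dne^{-\ell}\text{ vertices have level }\ell,\text{ each of degree at most }e^{\ell+1}.\tag{3}$$

Let $X$ consist of $H$ and all out-neighbours of vertices of $H$, and put $L=V(G)\setminus X$. At most $d(d+1)|H|=o(n)$ edges have their tail in $X$. By Theorem 1 with $\Delta=e^{\omega^2}$, the graph $G-H$ has $O(n\log\omega)$ edges. Every remaining edge joins $L$ to $H$, so
$$e(G)\le e(L,H)+o(n\omega).\tag{4}$$
All edges between $L$ and $H$ are directed towards $H$. Thus each vertex of $L$ has at most $d$ neighbours in $H$.

Let $W$ be the set of vertices of $L$ with at least $\beta\omega+k$ neighbours in $H$. It suffices to prove that $|W|\le n/\omega$, since then
$$e(L,H)\le(\beta\omega+k)n+dn/\omega=\beta n\omega+O(n).$$
Suppose instead that $|W|>n/\omega$.

**Step 2: choosing $k$ neighbours with close levels.** We claim that every $a\in W$ has distinct neighbours $v_1(a),\dots,v_k(a)\in H$ whose levels $\ell_1\ge\dots\ge\ell_k$ satisfy
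$$\ell_1+\dots+\ell_k\ge(k-1+\delta)\ell_1.\tag{5}$$

Let $\lambda_1\ge\dots\ge\lambda_h$ be the levels of the neighbours of $a$ in $H$, and put $r=h-k+1\ge\beta\omega$. Every $\log\lambda_j$ lies in $[0,\omega]$. For $0\le i\le k-1$, telescoping gives
$$\frac1r\sum_{j=1}^r(\log\lambda_j-\log\lambda_{j+i})\le\frac{i\omega}r\le\frac i\beta.$$
By convexity of the exponential function,
$$\frac1r\sum_{j=1}^r\sum_{i=0}^{k-1}\frac{\lambda_{j+i}}{\lambda_j}\ge\sum_{i=0}^{k-1}e^{-i/\beta}=k-1+\delta.$$
So some $k$ consecutive terms $\lambda_j,\dots,\lambda_{j+k-1}$ satisfy (5), proving the claim.

There are at most $(\log n)^k=e^{k\omega}$ possible level sequences, and $G$ is $(d+1)$-colourable. Hence there is an independent set $W'\subseteq W$ with $|W'|\ge ne^{-O(\omega)}$ on which the sequence $(\ell_1,\dots,\ell_k)$ is constant.

**Step 3: finding a frame.** In case (a), let $G'$ be the bipartite graph formed by the edges between $L$ and $H$. In case (b), let $G'=G[L\cup H]$. In both cases $G'$ is triangle-free and has no induced $k$-regular subgraph. From now on, adjacency refers to $G'$, with the inherited orientation. Levels are unchanged.

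Put $p=1/(2k(k+1)d)$. Independently, each vertex of $H$ receives label $i$ with probability $p$ for each $i\in[k]$, and is otherwise unlabelled. Let $B_i$ be the set of vertices of level $\ell_i$ and label $i$ that have no labelled out-neighbour. The sets $B_i$ are disjoint and their union is independent. Let $A$ be the set of vertices of $W'$ with exactly one neighbour in each $B_i$.

Fix $a\in W'$. Let $Y$ consist of the neighbours of $a$ in $H$ other than $v_1(a),\dots,v_k(a)$, together with the out-neighbours in $H$ of these $k$ vertices. Then $|Y|\le(k+1)d$. Since $G'$ is triangle-free, $Y$ contains no $v_i(a)$. If each $v_i(a)$ gets label $i$ and all of $Y$ is unlabelled, then $a\in A$. Therefore
$$\mathbb P(a\in A)\ge p^k(1-kp|Y|)\ge p^k/2.$$

So some outcome gives a $k$-frame with $m=|A|\ge p^k|W'|/2\ge ne^{-O(\omega)}$. By (3), we have $\log(m/|B_i|)\ge\ell_i-O(\omega)$, and we may take $M=e^{\ell_1+1}$ in Proposition 6. Using its bound $CM^{k-1}\log(2m)$ and taking logarithms, we get
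$$\ell_1+\dots+\ell_k\le(k-1)\ell_1+O(\omega).$$
With (5) this gives $\delta\ell_1=O(\omega)$, contradicting $\ell_1\ge\omega^2-1$.

Thus $|W|\le n/\omega$, and (4) gives $e(G)\le(\beta+o(1))n\omega$. Since $\beta>\beta_k$ was arbitrary, the upper bound follows. ∎

## 6. The lower bound in Theorem 3

We use the random construction of Pyber, Rödl and Szemerédi [17], also used in [5], with optimised part sizes. We produce a bipartite graph with no $k$-regular subgraph, which bounds both $f$ and $F_\triangle$ from below.

Fix $0<\alpha<\alpha_k$. By the definition of $\alpha_k$,
$$\gamma=(k-1)\left(1-\frac{\varphi(\alpha)}k\right)-1>0.$$
Put $\omega=\log\log n$ and $h=\lfloor\alpha(\omega-\log\omega)\rfloor$. For $j\in[h]$ put
$$\ell_j=e^{-j/\alpha}\log n,\qquad n_j=\lceil ne^{-\ell_j}\rceil.$$
Then $\omega\le\ell_j\le\log n$. Hence $n_j\le2ne^{-\ell_j}$ and $\sum_jn_j\le2hne^{-\omega}=o(n)$.

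Partition $n$ vertices into sets $A,B_1,\dots,B_h$ with $|B_j|=n_j$. Join each vertex of $A$ to one uniformly random vertex in each $B_j$, making all choices independently. The resulting bipartite graph has $h|A|=(\alpha-o(1))n\omega$ edges.

Suppose a $k$-regular subgraph has $s$ vertices in $A$ and $t_j$ vertices in $B_j$. Counting its edges in total and at each $B_j$ gives
$$s\ge1,\qquad\sum_jt_j=s,\qquad t_j\le\min\{s/k,\,n_j\}.\tag{6}$$
Fix integers satisfying (6) and put $\Lambda=\log(n/s)$. Since $s\le\sum_jn_j$, we have $\Lambda\ge\omega-\log(2h)$, and so $\log h=o(\Lambda)$. All error terms below are uniform in $s$ and $(t_j)$. Factors with $t_j=0$ are read as $1$.

We bound the probability that such a subgraph exists.

- Its vertices in $A$ can be chosen in at most $e^{s(\Lambda+1)}$ ways.
- Its vertex sets $T_j\subseteq B_j$ can be chosen in at most $\prod_j(en_j/t_j)^{t_j}$ ways.
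- There are at most $h^{ks}$ ways to specify which $k$ parts each chosen vertex of $A$ uses. Part $B_j$ must be used exactly $kt_j$ times.

Given these choices, the specified random neighbours all lie in the sets $T_j$ with probability $\prod_j(t_j/n_j)^{kt_j}$. So the probability in question is at most
$$e^{(1+o(1))s\Lambda}\prod_j(t_j/n_j)^{(k-1)t_j}.\tag{7}$$

Let $J=\{j:\ell_j\le\Lambda+2\log h\}$. For $j\notin J$ we have $t_j\le n_j\le2s/h^2$. Therefore
$$\sum_{j\in J}t_j\ge(1-2/h)s.$$
By (6), $\sum_{j\in J}t_j\ell_j$ is at most $s/k$ times the sum of the $k$ largest values $\ell_j$ with $j\in J$ (or of all of them, if $|J|<k$). The $\ell_j$ form a geometric progression with ratio $e^{-1/\alpha}$, so
$$\sum_{j\in J}t_j\ell_j\le\frac sk\,\varphi(\alpha)(\Lambda+2\log h).$$
Use $t_j/n_j\le s/n_j\le e^{\ell_j-\Lambda}$ for $j\in J$, and $t_j/n_j\le1$ for $j\notin J$. This gives
$$\prod_j(t_j/n_j)^{t_j}\le\exp\Big(\sum_{j\in J}t_j(\ell_j-\Lambda)\Big)\le\exp\left(-\Big(1-\frac{\varphi(\alpha)}k-o(1)\Big)s\Lambda\right).$$
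Hence (7) is at most $e^{-(\gamma-o(1))s\Lambda}$.

For each $s$ there are at most $h^s=e^{o(s\Lambda)}$ sequences $(t_j)$. Since $\Lambda\ge(1-o(1))\omega$, for large $n$ the probability that any $k$-regular subgraph exists is at most
$$\sum_{s\ge1}e^{-\gamma s\omega/2}=o(1).$$
Since $\alpha<\alpha_k$ was arbitrary, Theorem 3 follows. ∎

## 7. Remaining questions

We have not determined the best dependence of $C_k$ on $k$ in Theorem 1 when triangles are allowed. For fixed $k$, Theorem 3 also leaves open whether $f(n,k)/(n\log\log n)$ converges and, if so, to which point of $[\alpha_k,\beta_k]$.
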